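# Planar Semidefinite Programs Are as Hard as General Ones: A Treewidth Dichotomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** A sparse semidefinite program (SDP) of bounded treewidth can be solved in near-linear time by chordal conversion. We ask whether a weaker structure, such as planarity, can do the same. We prove that every standard-form SDP of size $N$, counting the nonzeros of the data and the entries of the matrix variables, reduces in near-linear time to the MAX-CUT relaxation of a weighted planar graph on $O(N\log N)$ vertices. If the program has treewidth $t$, then the graph has treewidth $O(\sqrt t)$. Nested dissection gives the reverse reduction, so at high accuracy the two problems have the same complexity up to polylogarithmic factors. It follows that the SDPs over any minor-closed class of sparsity patterns are either solvable in near-linear time or as hard as all standard-form SDPs, according to whether the class has bounded treewidth. It also follows that the squaring of the treewidth in chordal conversion is inherent in the problem. In particular, a truly subquadratic algorithm for the planar MAX-CUT relaxation would give one for all sparse linear programs and linear systems.

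## 1 Introduction

Let $C,A_1,\dots,A_m$ be sparse symmetric matrices of order $n$, and suppose that we want a high-accuracy solution of

$$\min_{X\succeq0}\ \langle C,X\rangle\quad\text{s.t.}\quad\langle A_i,X\rangle\le b_i\quad(i=1,\dots,m).\tag{SDP}$$

The nonzeros of the data form the *aggregate sparsity graph* $G$. Chordal conversion [9] takes a tree decomposition of $G$ and replaces $X\succeq0$ by one semidefinite constraint per bag. Zhang [25] gave a condition under which this is provably fast. Let $\overline G$ be obtained from $G$ by completing the support of each $A_i$ to a clique. If $\overline G$ has treewidth $\tau$, then the Schur complement equation of the converted problem has frontsize at most $\frac12(\tau+1)(\tau+2)$. For bounded $\tau$, an interior-point iteration therefore takes linear time, and Gu and Song [13] showed that the whole solution takes near-linear time.

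This leaves two questions about the problem itself, regardless of the solver. Is bounded treewidth necessary, or do small separators suffice for a speedup? And must the treewidth be squared? For linear systems and linear programs, small separators do suffice: on planar graphs, both are solved in about $n^{3/2}$ operations [7, 17]. For SDPs the picture is different.

**Example 1.1 (Planar MAX-CUT).** The Goemans–Williamson relaxation [11] of a graph $G=(V,E)$ with weights $w_{ab}>0$ is

$$\max_{X\succeq0}\ \tfrac12\sum_{ab\in E}w_{ab}\,(1-X[a,b])\quad\text{s.t.}\quad X[a,a]=1\quad(a\in V).\tag{MC}$$

Here $\overline G=G$. If $G$ is planar, then it has separators of size $O(\sqrt n)$, and MAX-CUT itself can be solved exactly in $O(n^{3/2}\log n)$ time [23]. Chordal conversion, however, turns a separator of size $\sqrt n$ into a dense block of order about $n$ in the Schur complement. Factoring this block is as expensive, up to a constant, as factoring the Schur complement of the unconverted problem. ∎

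In this paper, we show that this obstacle is not specific to chordal conversion. The planar case of (MC) already contains every problem that a general-purpose solver accepts, with only a logarithmic increase in size.

### 1.1 Our results: Complexity of planar SDPs

General-purpose solvers take their input in the standard form

$$\min_x\ \mathbf c^Tx\quad\text{s.t.}\quad\mathbf Ax=\mathbf b,\quad x\in\mathcal K,\tag{STD}$$

where $x$ lists the lower-triangular entries of symmetric blocks $X_1,\dots,X_\ell$, and $x\in\mathcal K$ means that every $X_j\succeq0$. The *size* $N$ is the total number of rows, columns and nonzeros of $\mathbf A$. We place no restriction on the pattern of $\mathbf A$. Blocks of order one give an arbitrary linear program.

Our main result, Theorem 3.1, reduces (STD) in near-linear time to (MC) on a planar graph with $O(N\log N)$ vertices. If (STD) has treewidth $t$, then the graph has treewidth $O(\sqrt t)$. This answers both questions.

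1. **The treewidth must be squared** (Corollary 3.3). Planar (MC) is solvable in $\tilde O(n^\beta\tau^{2\alpha})$ time if and only if (STD) is solvable in $\tilde O(N^\beta t^{\alpha})$ time.
2. **Bounded treewidth is necessary** (Corollary 3.4). Among minor-closed classes of sparsity patterns, those of bounded treewidth admit near-linear time algorithms, and every other class is as hard as (STD).

For instance, solving planar (MC) in $\tilde O(n^{3/2})$ time would solve every sparse linear program in $\tilde O(N^{3/2})$ time. A bound of $\tilde O(n\tau^{2-c})$ with $0<c\le 2$ would give $\tilde O(N^{2-c/2})$. To our knowledge, no exponent below two is known even for sparse linear systems; see [14].

A near-linear reduction may look impossible. The equations of (STD) can form an expander, in which every balanced cut is crossed by $\Omega(N)$ numbers, whereas the planar graph has separators of size about $\sqrt N$. The resolution is that each vertex of the graph carries a vector.

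**Example 1.2 (Storing $k^2$ numbers in $2k$ vectors).** Let $Y\in\mathbb R^{k\times k}$ have entries in $[-B,B]$, and set $\Lambda=kB$. Since $\|Y\|\le\Lambda$, the matrix

$$\frac12\begin{bmatrix}\Lambda I&-Y\\-Y^T&\Lambda I\end{bmatrix}$$

is positive semidefinite. It is thus the Gram matrix of vectors $p_1,\dots,p_k,q_1,\dots,q_k$ with

$$\|p_i-q_j\|^2=\Lambda+Y[i,j].$$

If $p_i$ is copied along row $i$ of a grid and $q_j$ along column $j$, then each entry of $Y$ can be read at its own grid point. ∎

We show that $O(\log k)$ such grids can apply any permutation to the $k^2$ stored numbers. This is enough to bring the variables of every equation to one place.

Two limits of the result should be kept in mind. It is a reduction, and gives no unconditional lower bound on time. Also, $N$ counts every entry of every block, so an SDP on an arbitrary sparse graph with $n$ vertices may have size $\Theta(n^2)$ in standard form. We do not claim that planar (MC) is as hard as (MC) on every sparse graph with the same number of vertices.

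### 1.2 Prior results: Lower bounds and hardness of structured problems

The closest lower bound is that of Zhang [25], who showed that chordal conversion followed by a Cholesky-based interior-point method takes $\Omega(\tau^6+m+n)$ time, where $\tau$ is the treewidth of $G$. That bound concerns one algorithm, and the paper leaves the necessity of its treewidth condition open. Our statements apply to all algorithms.

The form of our result follows Kyng and Zhang [15], who proved that several structured classes of linear systems are as hard as general ones, and Ding, Kyng and Zhang [6], who did the same for two-commodity flow and linear programming. Their hard classes do not have small separators.

Several of our tools are classical. The crossover in Section 4.2 is a vector version of the exclusive-or crossover for planar circuits [19]. Applied directly, it can square the size of the instance. The permutation network is due to Beneš and Waksman [3, 24], and the passage between Gram matrices and distances to Schoenberg [22]. Simulating equations by linkages is standard in distance geometry [1, 21], as is enforcing linear relations by a positive semidefinite energy [5]. The new step is to route the data through the distances between vectors, which avoids the quadratic loss.

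### 1.3 Other approaches

First-order methods solve (MC) on any graph in near-linear time to constant relative accuracy [2, 16]. Their cost grows polynomially in $1/\epsilon$. Our reduction needs inverse-polynomial accuracy, so it does not conflict with these results.

Some problems in which $\overline G$ has large treewidth become easy once their constraints are split using auxiliary variables, as in Zhang and Lavaei [26]. To cover them, we also state the dichotomy for an incidence graph $G^\bullet$, whose treewidth can be much smaller than that of $\overline G$.

## 2 Preliminaries

### 2.1 Notations and basic definitions

We count arithmetic operations on real numbers, including square roots. The notation $\tilde O(\cdot)$ hides factors polylogarithmic in the size of the instance and in $1/\epsilon$. All other hidden constants are absolute, except where a class of graphs is fixed. The size of (SDP) is $s=n+m+\operatorname{nnz}(C)+\sum_i\operatorname{nnz}(A_i)$.

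### 2.2 Treewidth

A *tree decomposition* of a graph is a tree whose nodes carry sets of vertices, called *bags*. Every edge must lie in a bag, and the bags that contain a given vertex must form a nonempty subtree. Its *width* is the largest bag size minus one, and the *treewidth* $\operatorname{tw}$ is the least possible width. Every clique lies in some bag. A decomposition supplied with an instance is assumed to have near-linear total length, as do all those that we construct.

The *incidence graph* $G^\bullet$ of (SDP) is obtained from $G$ by adding one vertex for each $A_i$, adjacent to the indices of its nonzero rows. These indices form a clique in $\overline G$, so $\operatorname{tw}(G^\bullet)\le\operatorname{tw}(\overline G)+1$.

**Definition 2.1 (Width of a standard-form problem).** Let $\Gamma$ have a vertex for each row and each column of $\mathbf A$. Join a row to a column when their entry is nonzero, and join any two columns of the same block. We say that (STD) has *width* $t$ if it comes with a tree decomposition of $\Gamma$ whose bags have at most $t$ vertices.

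A single bag is always available, so we assume $2\le t\le N$. For a linear program, the width can be taken to exceed the treewidth of the pattern of $\mathbf A\mathbf A^T$ by at most two.

### 2.3 Accuracy

**Assumption 2.2 (Normalization).** In (STD) and (SDP), the data have entries in $[-1,1]$, and some optimal solution has entries in $[-1,1]$.

Any other bound $R$ on the entries is handled by rescaling, which changes $\log(1/\epsilon)$ by $O(\log R)$. We write $\mathrm{opt}$ for the optimal value.

**Definition 2.3 (Accuracy).** A point $x\in\mathcal K$ is *$\epsilon$-accurate* for (STD) if $\|\mathbf Ax-\mathbf b\|_\infty\le\epsilon$ and $\mathbf c^Tx\le\mathrm{opt}+\epsilon$. Accuracy for (SDP) is defined in the same way. A solution of (MC) is $\epsilon$-accurate if it is feasible and within $\epsilon\max w_{ab}$ of optimal. For (SDP) and (MC), an algorithm need only output the entries of $X$ on the diagonal and on the edges of $G$.

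Problem (MC) is an instance of (SDP) with two inequalities per vertex. A matrix whose diagonal is within $\epsilon$ of one can be rescaled to be feasible, which changes each entry by $O(\epsilon)$. The two notions of accuracy therefore agree up to a polynomial factor.

## 3 Main results

Algorithm 1 outlines the reduction. Its three constructions are given in Section 4.

> **Algorithm 1 (Planar conversion).**
>
> **Input.** An instance of (STD) of size $N$ and width $t$, and an accuracy $\epsilon\in(0,1]$.
>
> **Output.** An $\epsilon$-accurate solution.
>
> 1. (Routing) Rewrite the problem as equations between squared distances, laid out on a planar graph.
> 2. (Uncrossing) Replace these equations by a planar linkage.
> 3. (Penalty) Replace the linkage by an instance of (MC), and solve it.
> 4. (Recovery) Read $x$ from the edge values, and add a small multiple of the identity to each block.

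**Theorem 3.1 (Planar MAX-CUT is universal).** *Given an instance of (STD) of size $N$ and width $t$, and $\epsilon\in(0,1]$, one can construct in $\tilde O(N)$ time a planar graph with*

1. *$O(N\log t)$ vertices and bounded degree,*
2. *a tree decomposition of width $O(\sqrt t)$,*
3. *positive integer weights of magnitude $(N/\epsilon)^{O(1)}$,*

*that has the following property. From the edge values of any feasible solution of (MC) whose objective is within $1$ of optimal, an $\epsilon$-accurate solution of (STD) can be computed in $O(N)$ time.*

The reverse direction is clique-tree conversion [9, 26] combined with nested dissection [10]. We prove it in Appendix A.

**Proposition 3.2 (Conversion to standard form).** *In each case below, solving an instance of (SDP) of size $s$ to accuracy $\epsilon$ reduces in $\tilde O(s)$ time to solving one instance of (STD) to accuracy $\epsilon/s^{O(1)}$.*

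1. *If $G$ is planar, then $N=O(s\log^3s)$. If moreover the problem is (MC), and a tree decomposition of $G$ of width $\tau\ge1$ is supplied, then $t=O(\tau^2\log^2s)$.*
2. *If $G^\bullet$ has bounded treewidth, then $N=O(s)$ and $t=O(1)$.*

**Corollary 3.3 (Equivalence of running times).** *Fix $\alpha\ge0$ and $\beta\ge1$. The following are equivalent.*

1. *On planar graphs with $n$ vertices and a supplied tree decomposition of width $\tau\ge1$, (MC) can be solved in $\tilde O(n^\beta\tau^{2\alpha})$ time.*
2. *Every instance of (STD) of size $N$ and width $t$ can be solved in $\tilde O(N^\beta t^\alpha)$ time.*

*Proof.* Theorem 3.1 gives $n=\tilde O(N)$ and $\tau^2=O(t)$, and requires accuracy $(\epsilon/N)^{O(1)}$. So the first statement implies the second. Proposition 3.2 gives $N=\tilde O(n)$ and $t=\tilde O(\tau^2)$, so the second implies the first. ∎

**Corollary 3.4 (Dichotomy).** *Let $\mathcal C$ be a minor-closed class of graphs, and consider the instances of (SDP) with $G^\bullet\in\mathcal C$.*

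1. *If $\mathcal C$ has bounded treewidth, then they can be solved in $\tilde O(s)$ expected time.*
2. *Otherwise, for every $\beta\ge1$, an algorithm that solves them in $\tilde O(s^\beta)$ time yields one that solves every instance of (STD) in $\tilde O(N^\beta)$ time.*

*The same holds with $\overline G$ in place of $G^\bullet$.*

*Proof.* In the first case, $G^\bullet$ has bounded treewidth under either hypothesis. Proposition 3.2 and Theorem 3.1 reduce the problem to (MC) on a graph with $O(s)$ vertices and bounded treewidth. On such graphs, the algorithm of Gu and Song [13] solves (MC) in $\tilde O(s)$ expected time.

A minor-closed class of unbounded treewidth contains every planar graph [20]. For (MC) we have $\overline G=G$, and $G^\bullet$ is $G$ with pendant vertices attached. Both are planar for the instances built in Theorem 3.1, which proves the second case. ∎

For example, Zhang [25] observes that a star-shaped power network makes $\overline G$ complete and chordal conversion slow. If each bus carries $O(1)$ constraints, then $G^\bullet$ has bounded treewidth, so this problem falls on the easy side of the dichotomy.

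## 4 Reduction to a planar graph (Proof of Theorem 3.1)

We pass through two systems of constraints on *points*, which are unknown vectors in a Euclidean space of unrestricted dimension. For a block $X_j$ of order $n_j$, we introduce a *group* of points $g_0,\dots,g_{n_j}$. With $D_{ab}=\|g_a-g_b\|^2$, we set

$$X_j[a,b]=\tfrac12(D_{0a}+D_{0b}-D_{ab})\qquad(1\le a,b\le n_j).\tag{1}$$

The right-hand side is $\langle g_a-g_0,g_b-g_0\rangle$. Hence every choice of points gives $x\in\mathcal K$, and every $x\in\mathcal K$ arises in this way.

Each system comes with a list of pairs of points, called *probes*. The probe $(p,q)$ *reads* $\|p-q\|^2$. There is one probe for each $D_{ab}$ with $a>b$, and one further *objective probe*.

**Definition 4.1 (Encoding).** A system *encodes* (STD) if the following hold for some number $\Lambda$ and some absolute constant $c$.

- **(C)** It has an exact solution in which all points have norm at most $N^c$ and the objective probe reads $\Lambda+\mathrm{opt}$.
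- **(S)** Let $0<\eta\le N^{-c}$. Suppose that every constraint holds to within $\eta$ and that the objective probe reads at most $\Lambda+\mathrm{opt}+\eta$. Then the vector $x$ obtained from the probes by (1) is within $N^c\eta$, entrywise, of an $N^c\eta$-accurate solution.

**Definition 4.2 (Distance systems and linkages).** In a *distance system*, every constraint is an equation

$$\sum_{l=1}^3\alpha_l\|p_l-q_l\|^2=\beta,\qquad|\alpha_l|\le1,\tag{2}$$

and every probe occurs in some equation with coefficient $\pm1$. The system is *laid out* on a graph $H$, whose vertices we call *sites*, if:

- each point has a connected set of sites, its *territory*;
- each equation and each probe is attached to a site that lies in the territories of all its points;
- each site lies in $O(1)$ territories and has $O(1)$ equations and probes attached.

A *linkage* has three kinds of constraints: *wires* $p_a=p_b$, *joints* $p_z=\theta p_a+(1-\theta)p_b$ with $\theta\in[0,1]$, and *bars* $\|p_a-p_b\|^2=\rho$. The error in a wire or joint is the norm of the difference of its two sides. The *graph* of a linkage has an edge for each wire, bar and probe, and a triangle for each joint. The probes share no edge with a constraint or with each other.

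The theorem follows from three lemmas, one for each construction in Algorithm 1.

**Lemma 4.3 (Routing).** *In $\tilde O(N)$ time, one can construct a distance system that encodes (STD), laid out on a plane graph $H$ with maximum degree $4$, with $O(N\log t)$ sites, and with a tree decomposition of width $O(\sqrt t)$.*

**Lemma 4.4 (Uncrossing).** *From this distance system, one can construct in $\tilde O(N)$ time a linkage that encodes (STD). Its graph is planar and has bounded degree, $O(N\log t)$ vertices, and a tree decomposition of width $O(\sqrt t)$.*

**Lemma 4.5 (Penalty).** *Let a linkage of bounded degree have $M$ points, constraints and probes in total. Suppose that it has an exact solution in the ball of radius $R\ge1$ whose objective probe reads $L$. Given $R$ and $\eta\in(0,1]$, one can construct in $O(M)$ time a number $\sigma>0$ and a graph with positive integer weights of magnitude $(MR/\eta)^{O(1)}$ such that the following hold.*

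1. *The graph is obtained from that of the linkage by adding a common neighbor to the ends of each bar and then subdividing some edges once. No probe is subdivided, except for the objective probe.*
2. *If the Gram matrix of unit vectors $v_a$ is within $1$ of optimal for (MC), then the points $p_a=v_a/\sigma$ satisfy every constraint to within $\eta$, and the objective probe reads at most $L+\eta$.*

*Proof of Theorem 3.1.* Take the linkage of Lemma 4.4, with its constant $c$, and apply Lemma 4.5 with $R=N^c$ and $\eta=\epsilon N^{-c-3}$. The two graph operations preserve planarity and bounded degree. They multiply the number of vertices by a constant, and need only new bags of size three.

The probe on an edge $ab$ reads $(2-2X[a,b])/\sigma^2$, so we can compute $x$ by (1). By (S), it is within $\gamma=\epsilon N^{-3}$, entrywise, of a $\gamma$-accurate solution. Adding $N\gamma I$ to each block puts $x$ in $\mathcal K$. Each row of $\mathbf A$, and also $\mathbf c$, has at most $N$ nonzeros. The resulting errors are therefore at most $\gamma+N(N+1)\gamma\le\epsilon$. ∎

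### 4.1 Routing through distances (Proof of Lemma 4.3)

We first split the problem into pieces of size $O(t)$, arranged along a tree. Call the quantities $D_{ab}$ with $a>b$ the *distances*, and write $x(D)$ for the vector given by (1).

**Lemma 4.6 (Local equations).** *In $\tilde O(N)$ time, one can construct a tree $T$ with at least one edge, with maximum degree $3$ and with $O(N/t)$ nodes, together with a system of $O(N)$ linear equations. Its variables are the distances and some auxiliary scalars, including a scalar $y_0$. The following hold.*

1. *Each equation has at most three terms, with coefficients in $[-1,1]$. Each variable occurs in at most three equations, and $y_0$ occurs in at least one.*
2. *Each group, scalar and equation is assigned to a node of $T$. Each node receives $O(t)$ variables and equations. An equation uses only variables from its own node and the neighboring nodes.*
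3. *If $\mathbf Ax(D)=\mathbf b$ and $0\le D\le4$, then the equations have a solution with all scalars in $[-12N,12N]$ and $y_0=\mathbf c^Tx(D)$.*
4. *If all equations hold to within $\eta$, then $\|\mathbf Ax(D)-\mathbf b\|_\infty$ and $|y_0-\mathbf c^Tx(D)|$ are $O(N^2\eta)$.*

*Proof.* Drop any zero rows of $\mathbf A$, and treat $\mathbf c^T$ as one more row, with an entry in every column. By (1), each nonzero of $\mathbf A$ and each entry of $\mathbf c$ becomes at most three *terms* $\alpha D_{ab}$ with $|\alpha|\le1$. There are at most $3N$ terms.

Call the terms and the groups *items*. Give a term weight $1$, and a group weight $(n_j+1)^2\le4t$. The total weight is $O(N)$. The items *of a row* are its terms. The items *of a distance* are its group and the terms in which it appears.

*Placing the items.* Assign each term of $\mathbf A$ to a bag that contains its row and its column. Assign each group, and the objective terms of its block, to a bag that contains all columns of the block. Then replace each node of the decomposition by a path, so that the new tree has maximum degree $3$ and at most one item per node.

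Each edge of the new tree lies in, or leaves, the path of some bag $J$. A row of $\mathbf A$ with items on both sides of this edge belongs to $J$. If a distance has items on both sides, then one of its terms is separated from its group, and the column of that term belongs to $J$. Hence at most $t+1$ rows and $3t$ distances have items on both sides of any edge.

*Cutting the tree.* Root the tree and sweep upward. Mark a node when the total weight of itself and of the descendants joined to it through unmarked nodes reaches $t$. This marks $O(N/t)$ nodes, and leaves unmarked components of weight less than $t$. Also mark the lowest common ancestors of all pairs of marked nodes. This at most doubles their number, and each unmarked component now has at most two neighbors.

Take the marked nodes and the unmarked components as the nodes of $T$. If there is only one, add an empty neighbor. Each node of $T$ has weight $O(t)$ and degree at most $3$. Say that a row or distance is *present* at the nodes of the smallest subtree of $T$ that spans its items. If it is present at $u$, then it has an item in $u$ or has items on both sides of an edge at $u$. So $O(t)$ rows and distances are present at each node.

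*Writing the equations.* For each row and each distance, build a tree of maximum degree $3$ whose leaves are its items. Its nodes are labeled by nodes of $T$, with each item labeled by its own node, and neighbors have equal or adjacent labels. It suffices to use $O(1+i_u)$ nodes with label $u$ for each $u$ at which the row or distance is present, where $i_u$ is the number of its items in $u$. Each node of these trees carries a scalar, assigned to its label.

In the tree of a distance, the scalar at the group is the distance itself, and we equate the scalars at the two ends of each edge. The tree of a row is rooted so that each node has at most two children. The scalar at a leaf equals the coefficient of its term times the copy of the distance at that term. Every other scalar equals the sum of its children. The root is set equal to the corresponding entry of $\mathbf b$, except in the objective row, where it is named $y_0$.

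Claims 1 and 2 hold by construction. Claim 3 holds because a partial sum has at most $3N$ terms, each at most $4$ in absolute value. For claim 4, each copy is within $O(N\eta)$ of its distance, and each row adds up $O(N)$ copies. ∎

We now place these equations in the plane. We use the theorem of Beneš and Waksman [3, 24]: every permutation of $\{0,1\}^d$ is a composition of $2d-1$ permutations, each of which alters only one prescribed bit, and these can be found in $O(d2^d)$ time.

*Proof of Lemma 4.3.* Let $k\ge2$ be a power of two such that $k^2$ is a sufficiently large constant multiple of $t$, up to rounding. Put $d=2\log_2k$ and $\Lambda=12Nk$. We identify the positions $(i,j)$ of a $k\times k$ grid with $\{0,1\}^d$.

*The graph $H$.* Subdivide every edge of $T$ into a path with $2d$ edges. Replace each node of the subdivided tree by a $k\times k$ grid, called a *panel*. For each tree edge, choose a side of each of its two panels, and join the $i$-th site of one side to the $i$-th site of the other for all $i$. Different tree edges at a panel use different sides.

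The graph $H$ is planar: add the panels one leaf at a time in the outer face, reflecting each as needed. It has maximum degree $4$ and $O(k^2dN/t)=O(N\log t)$ sites. For a tree decomposition, sweep each panel with bags made of two consecutive rows and all four sides. Connect the sweeps by one bag per tree edge, holding the two joined sides. The width is $O(k)$.

*Arrays.* An *array* $Y$ consists of new points $p_1,\dots,p_k,q_1,\dots,q_k$, and has the *cells*

$$Y[i,j]=\|p_i-q_j\|^2-\Lambda.$$

It *occupies* a panel if, for each $i$, the territories of $p_i$ and $q_i$ both contain row $i$ and column $i$ of that panel. Both points of cell $(i,j)$ are then available at site $(i,j)$. The union of row $i$ and column $i$ contains the $i$-th site of every side. So an array that occupies two adjacent panels has connected territories.

*Storing the variables.* For each node $u$ of $T$, let an array $Y_u$ occupy panel $u$. Give each group assigned to $u$ a square of $(n_j+1)\times(n_j+1)$ sites, and each scalar a single site. These squares can be chosen disjoint. Indeed, after their sides are rounded up to powers of two, their total area is at most $k^2$, and they can be packed largest first.

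A scalar is represented by the cell of $Y_u$ at its site, and the cell of $y_0$ gives the objective probe. The territory of $g_a$ is row $a$ and column $a$ of its square. At position $(a,b)$ of the square, for $a>b$, we attach the probe $(g_a,g_b)$ and the equation stating that the cell of $Y_u$ there equals $\|g_a-g_b\|^2$.

*Moving the variables.* Give the equations assigned to a node $u'$ distinct sites in panel $u'$. Fix a node $u$ equal or adjacent to $u'$. Join the site of each variable at $u$ to the sites of the equations at $u'$ that use it. This bipartite graph has maximum degree $3$, so it splits greedily into at most five matchings.

Extend each matching to a permutation $\pi$ of the positions. Write $\pi=\pi_{2d}\circ\dots\circ\pi_1$, where $\pi_r$ alters only the bit $e_r$ and the last factor is the identity. Choose a walk $w_0=u,w_1,\dots,w_{2d}=u'$ through the panels. If $u\ne u'$, it follows the subdivided edge between them. If $u=u'$, it goes halfway along an incident edge and returns.

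Set $Z_0=Y_u$. For $r=1,\dots,2d$, let a new array $Z_r$ occupy the panels $w_{r-1}$ and $w_r$. At each site $z$ of panel $w_{r-1}$, attach the equation

$$Z_r[z]=Z_{r-1}[\pi_r^{-1}(z)].\tag{3}$$

The position $\pi_r^{-1}(z)$ is either $z$ or $z$ with bit $e_r$ flipped. To make its two points available at $z$, we enlarge the territories of $Z_{r-1}$ in this panel.

- If $e_r$ is a bit of the row index, each $p_i$ also receives row $i\oplus e_r$. This row meets column $i$, so the territory stays connected.
- If $e_r$ is a bit of the column index, each $q_j$ also receives column $j\oplus e_r$, which meets row $j$.

The equations (3) give $Z_{2d}[\pi(z)]=Y_u[z]$, and $Z_{2d}$ occupies panel $u'$. Thus every equation of Lemma 4.6 can be attached to its site, written in terms of the cells delivered there.

All equations have the form (2). Each panel is visited $O(1)$ times by $O(1)$ walks, so it is occupied by $O(1)$ arrays. Each array places $O(1)$ points at a site. The system is therefore laid out on $H$. The probe $(g_a,g_b)$ occurs with coefficient $\pm1$ in its storage equation, and the objective probe does so in an equation (3) with $r=1$.

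*Encoding.* For (C), take an optimal solution with entries in $[-1,1]$ and realize its blocks by groups with $g_0=0$. Then $0\le D\le4$. Choose the scalars by claim 3 of Lemma 4.6, set the unused cells of each $Y_u$ to zero, and fill the arrays $Z_r$ by (3). Every cell lies in $[-12N,12N]$, so Example 1.2 realizes every array.

For (S), give each distance its true value and each scalar the value of its cell. Every delivered value is within $(2d+1)\eta$ of its variable, so the equations of Lemma 4.6 hold to within $O(d\eta)$. Moreover $y_0\le\mathrm{opt}+\eta$. By claim 4, the vector $x(D)\in\mathcal K$ is $O(N^2d\eta)$-accurate. ∎

### 4.2 Removing the crossings (Proof of Lemma 4.4)

*From equations to norms.* For vectors $u_1,u_2,u_3$, the average of $\|u_1\pm u_2\pm u_3\|^2$ over all signs equals $\sum_l\|u_l\|^2$. If the vectors are pairwise orthogonal, then every choice of signs gives this value. The same holds for two vectors.

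Let $\rho=4N^{2c}$, where $c$ is the constant of the distance system. This bounds all squared distances in the solution given by (C). Consider an equation (2), and put $u_l=\sqrt{|\alpha_l|}\,(p_l-q_l)$. Below, each $\xi_l$ and $\zeta_l$ is the difference of two new points, whose territory is the site of the equation. For all choices of signs, we impose

$$\begin{aligned}&\|u_l\pm\xi_l\|^2=\rho&&\text{if }\alpha_l\ge0,\\&\|u_l\pm\zeta_l\|^2=\rho,\quad\|\zeta_l\pm\xi_l\|^2=2\rho&&\text{if }\alpha_l<0,\\&\|\xi_1\pm\xi_2\pm\xi_3\|^2=3\rho-\beta.\end{aligned}\tag{4}$$

Averaging over signs in the first two lines gives $\|\xi_l\|^2=\rho-\alpha_l\|p_l-q_l\|^2$ in both cases. Averaging in the last line then gives (2). If (4) holds to within $\eta$, then (2) holds to within $7\eta$, and $\|u_l\|^2\le\rho+\eta$. Conversely, the solution in (C) extends to (4) by placing each $\xi_l$ and $\zeta_l$, with the required length, in its own new dimension.

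*From norms to bars.* Each constraint in (4) prescribes the norm of a combination $\sum_i\lambda_ip_i$ with $\sum_i\lambda_i=0$. The positive coefficients sum to some $\kappa\in[1,3]$. The combination is therefore $\kappa$ times the difference of two convex combinations, each of at most three points. We build each convex combination with at most two joints, and connect the two by a bar.

Now create one copy of each point at each site of its territory. Connect by a wire any two copies of the same point at adjacent sites. Give each joint, bar and probe its own private vertices, and connect them by wires to the local copies or joint outputs that they stand for.

*The drawing.* Thicken the plane drawing of $H$ so that each site is a disc and each edge is a band. The wires between adjacent sites run in parallel along the bands. Each disc must hold $O(1)$ vertex-disjoint triangles and edges, which come from the joints, bars and probes, and $O(1)$ wires. Draw the triangles and edges first, disjointly. Their complement in the disc is connected, so the wires can be drawn around them, with $O(1)$ crossings per disc and only two wires at each crossing.

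At a crossing, cut both wires. Insert new endpoints $a,a'$ on the first and $b,b'$ on the second, and a new point $z$ in the middle. Impose the three joints

$$p_z=\tfrac12(p_a+p_b),\qquad p_z=\tfrac12(p_a+p_{b'}),\qquad p_z=\tfrac12(p_{a'}+p_b).\tag{5}$$

Their graph is the path $b',a,b,a'$ together with a vertex $z$ adjacent to all four. It can be drawn at the crossing with $a,b,a',b'$ in this cyclic order. The joints can be satisfied for any values of $p_a=p_{a'}$ and $p_b=p_{b'}$. Conversely, if they hold to within $\eta$, then subtracting them gives

$$\|p_a-p_{a'}\|\le4\eta,\qquad\|p_b-p_{b'}\|\le4\eta.$$

The resulting graph is planar and has bounded degree. Each site has $O(1)$ vertices, and every edge stays within a site or joins adjacent sites. Replacing each site in each bag by its vertices gives the required tree decomposition.

*Encoding.* Property (C) is inherited, because each new vertex is placed at a convex combination of points of the extended solution.

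For (S), suppose that all constraints hold to within $\eta$. Any two vertices that stand for the same point or joint output are connected by a chain of $O(N\log t)$ wires and crossovers. Each step of the chain has length at most $4\eta$. Choose one copy of each point as its position. Then each end of a bar or probe is within $N^{O(1)}\eta$ of the convex combination of positions that it stands for.

All bars have length $N^{O(1)}$. So the positions satisfy (4), and hence (2), to within $N^{O(1)}\eta$. Each probed pair occurs in (2) with coefficient $\pm1$, so the bound on $\|u_l\|^2$ shows that its distance is also $N^{O(1)}$. The readings in the linkage therefore differ from those of the positions by $N^{O(1)}\eta$. Property (S) for the linkage now follows from (S) for the distance system, with a larger constant $c$. ∎

### 4.3 From linkages to MAX-CUT (Proof of Lemma 4.5)

The idea is to place the linkage on a small cap of the unit sphere. The cap is nearly flat, so joints can be satisfied approximately, while its curvature is enough to measure the length of a bar. Choose $\mu$ and $\sigma$ by

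$$\mu=\frac{\eta^2}{16(4R^2+1)},\qquad(M+1)\,\sigma^2R^4=\frac{\mu\eta}2.$$

For each bar $ab$ with right-hand side $\rho$, add a vertex $z$ adjacent to $a$ and $b$, and put $\gamma=\sqrt{4-\sigma^2\rho}$. Since $\rho\le4R^2$, we have $1\le\gamma\le2$. For unit vectors $v_a$, define

$$F=\sum_{\text{wires}}\frac{\|v_a-v_b\|^2}{\sigma^2}+\sum_{\text{joints}}\frac{\|v_z-\theta v_a-(1-\theta)v_b\|^2}{\sigma^2}+\sum_{\text{bars}}\frac{\|v_a+v_b-\gamma v_z\|^2}{\sigma^4}.$$

With $a_0b_0$ the objective probe, define also

$$\Phi=F+\mu\,\sigma^{-2}\|v_{a_0}-v_{b_0}\|^2.$$

*The minimum of $\Phi$ is at most $\mu(L+\eta/2)$.* Map the exact solution to the sphere by

$$v_a=(1-h_a,\ \sigma p_a),\qquad h_a=1-\sqrt{1-\sigma^2\|p_a\|^2}\in[0,\sigma^2R^2].$$

The wires contribute nothing. A joint is violated only in the first coordinate, by at most $\sigma^2R^2$, so it contributes at most $\sigma^2R^4$. For a bar, we have $\|v_a+v_b\|^2=\gamma^2-(h_a-h_b)^2$, so $\|v_a+v_b\|$ is within $\sigma^4R^4$ of $\gamma$. Taking $v_z$ in the direction of $v_a+v_b$, the bar contributes at most $\sigma^4R^8\le\sigma^2R^4$. The last term of $\Phi$ is at most $\mu(L+\sigma^2R^4)$. The total is at most $\mu L+(M+1)\sigma^2R^4$, as claimed.

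*Near-minimizers satisfy claim 2.* Suppose that $\Phi\le\mu(L+\eta)$, and set $p_a=v_a/\sigma$. Both parts of $\Phi$ are nonnegative. So the objective probe reads at most $L+\eta$, and

$$F\le\mu(4R^2+1)=\eta^2/16.$$

Every wire and joint therefore holds to within $\eta/4$. For a bar, the triangle inequality gives $\big|\|v_a+v_b\|-\gamma\big|\le\sigma^2\eta/4$. Multiply this by $\|v_a+v_b\|+\gamma\le4$, and use $\|v_a+v_b\|^2=4-\|v_a-v_b\|^2$. The result is $\big|\|p_a-p_b\|^2-\rho\big|\le\eta$.

It thus suffices to minimize $\Phi$ to within $\mu\eta/2$.

*Positive integer weights.* On unit vectors, $\Phi$ equals a constant plus $\sum_{ab}c_{ab}\langle v_a,v_b\rangle$. The sum runs over the edges of the graph, and $c_{ab}=O(\sigma^{-4})$. Probes other than the objective have $c_{ab}=0$.

An edge with $c_{ab}\ge0$ receives weight $c_{ab}$. An edge with $c_{ab}<0$ is subdivided by a new vertex $z$, with weight $W$ on $az$ and weight $|c_{ab}|$ on $zb$. Up to the constant $W$, these two edges contribute

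$$c_{ab}\langle v_a,v_b\rangle+\tfrac W2\|v_a+v_z\|^2+|c_{ab}|\langle v_a+v_z,v_b\rangle.$$

This is at least $c_{ab}\langle v_a,v_b\rangle-c_{ab}^2/(2W)$, and equals $c_{ab}\langle v_a,v_b\rangle$ when $v_z=-v_a$. Finally, replace each weight $w$ by $\lfloor Kw\rfloor+1$.

Maximizing (MC) is the same as minimizing $\sum w_{ab}\langle v_a,v_b\rangle$, with errors doubled. If the final graph has edge set $E$, then a solution within $1$ of optimal minimizes $\Phi$ to within

$$\frac{2+2|E|}{K}+\sum_{ab}\frac{c_{ab}^2}{2W}.$$

This is at most $\mu\eta/2$ for suitable $K$ and $W$ of magnitude $(MR/\eta)^{O(1)}$. ∎

## 5 Conclusions and future directions

Chordal conversion turns a separator of size $\tau$ into about $\tau^2$ coupled variables. We have shown that all of this capacity can be used, even by the MAX-CUT relaxation of a planar graph of bounded degree. As a result, bounded treewidth is the only minor-closed condition that gives near-linear time at high accuracy, unless every standard-form SDP can be solved in near-linear time. Beyond bounded treewidth, a faster worst-case algorithm for planar SDPs must improve on general-purpose solvers for all of their inputs.

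Several questions remain. The exponent shared by the two problems in Corollary 3.3 is unknown. Our graphs have weights that span a polynomial range, and the unweighted planar relaxation could be easier. It is also open whether the Lovász theta problem on planar graphs is universal, and whether planar SDPs are as hard as SDPs on arbitrary sparse graphs with the same number of vertices.

## Appendix A. Conversion to standard form (Proof of Proposition 3.2)

*Clique-tree conversion.* Take a tree decomposition of $G$ with bags $J_u$. Introduce a block $X_u\succeq0$ indexed by each $J_u$, and require adjacent blocks to agree on their common entries. Assign each nonzero of $C$ and of the $A_i$ to a bag that contains both its indices. Write constraint $i$ as

$$\tfrac1{2s}\langle A_i,X\rangle+y_i=\tfrac1{2s}b_i,\qquad y_i\ge0,$$

and take $\frac12\langle C,X\rangle$ as the objective. This is an instance of (STD) of size $N=O(s+\sum_u|J_u|^2)$.

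By the theorem of Grone et al. [12], a matrix specified on the bags has a positive semidefinite completion whenever each bag's submatrix is positive semidefinite. So the two problems are equivalent, and Assumption 2.2 is preserved.

Given an $\epsilon'$-accurate solution, read each entry of $X$ from one of the blocks that contain it. All copies of an entry agree to within $N\epsilon'$. After adding $nN\epsilon'I$, every bag's submatrix is positive semidefinite, so the result has a completion. It is $(sN)^{O(1)}\epsilon'$-accurate for (SDP).

*Width.* Suppose that the $J_u$ are the restrictions to $G$ of the bags $K_u$ of a decomposition of $G^\bullet$. For a nonzero $A_i[a,b]$, the vertices $i,a,b$ form a clique in $G^\bullet$, so we can assign it to a bag that contains all three. We decompose $\Gamma$ on the same tree with its edges subdivided.

- The bag at $u$ holds the columns of $X_u$ and the constraints in $K_u$.
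- The bag on an edge $uu'$ holds the agreement rows of that edge, their columns, and the constraints in $K_u\cap K_{u'}$.
- Each slack $y_i$ goes into a new leaf bag with its row.

Hence $t=O(\max_u|K_u|^2)$. If $G^\bullet$ has bounded treewidth, then a decomposition of bounded width can be found in linear time [4]. This proves part 2.

*Planar graphs.* We follow the nested dissection analysis of Gilbert and Tarjan [10]. By the planar separator theorem [18], each connected vertex set $U$ has a subset $S_U$ with $|S_U|\le\sqrt{8|U|}$ whose removal leaves components of size at most $\frac23|U|$. It can be found in linear time. If a decomposition of width $\tau$ is supplied, then the intersection of $U$ with one of its bags is also such a separator, and we use the smaller of the two. The restrictions of that decomposition to disjoint sets $U$ have near-linear total length.

Start from the components of $G$, and recurse on the components of $U\setminus S_U$. Let $J_U$ consist of $S_U$ and the outside neighbors of $U$. These bags form a tree decomposition with $h=O(\log n)$ levels. Each $J_U$ lies in the union of the separators of $U$ and its ancestors. In particular, $|J_U|\le h(\tau+1)$ when $\tau$ is supplied.

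Fix a node $A$, and consider its proper descendants $U$ on one level. Put $d_{AU}=|J_U\cap S_A|$. These sets $U$ are disjoint and connected, so contracting them gives a planar bipartite graph between them and $S_A$. Such a graph has at most twice as many edges as vertices. Applied to the sets with $d_{AU}\ge3$, this gives $\sum(d_{AU}-2)\le2|S_A|$, and hence $\sum d_{AU}\le6|S_A|$ over those sets. Over the whole level,

$$\sum_Ud_{AU}^2\le4|A|+6|S_A|^2\le52|A|.$$

The same bound holds for $U=A$. By the Cauchy–Schwarz inequality, and because $\sum_A|A|\le hn$,

$$\sum_U|J_U|^2\le h\sum_A\sum_{U\subseteq A}d_{AU}^2\le52h^3n.$$

For (MC), the decomposition extends to $G^\bullet$ by leaf bags of size two, so $t=O(h^2\tau^2)$. This proves part 1. ∎
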